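\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\uu}{\mathfrak u}
\newcommand{\nn}{\widehat{\mathfrak n}}
\newcommand{\gout}{\mathfrak g_{\mathrm{out}}}
\newcommand{\oZ}{\mathbb Z}
\newcommand{\oC}{\mathbb C}
\newcommand{\oX}{\mathbb X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\num}{\mathbf n}
\newcommand{\fus}{\boxtimes}
\newcommand{\dfus}{\boxtimes^{\mathbb L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rep}{Rep}
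\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sch}{sch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Appell Sums and the Verlinde Formula]{Appell Sums, Fusion Rings,
and the Verlinde Formula for Affine Lie Superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Verlinde formula for the simple affine vertex superalgebras
of $s\ell(m|n)$ with $m\neq n$, $osp(m|2n)$ with $m\neq1,2n+2$, $F(4)$,
and $G(3)$, at every positive integer level.  These models are
nonrational and have mock modular characters.  We show that the
Grothendieck ring of ordinary modules, under the fusion product, is the
quotient of the ring of finite-dimensional supercharacters by an
explicit vanishing ideal.

The numerator of every irreducible supercharacter in this category is a
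finite combination of multivariable Appell sums.  Its $S$-transform is
described by an integral kernel independent of~$\tau$.  This kernel
diagonalizes fusion and determines the composition factors of the fusion
product of any two irreducible modules.
\end{abstract}

\maketitle

\section{Introduction}

The fusion ring of a rational WZW model is a quotient of the character
ring of the underlying Lie algebra, and the modular $S$-matrix
diagonalizes it~\cite{V,TUY,T}.  We prove the corresponding statements
for Lie superalgebras.  The models are then nonrational: there are
infinitely many irreducible modules, they have nonsplit extensions, and
their characters involve Appell functions~\cite{KW2}.

Semikhatov, Taormina, and Tipunin~\cite{STT} found the $S$-transform of
$\widehat{s\ell}(2|1)$ characters by expressing them through
higher-level Appell functions.  The answer contains a Mordell-type
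integral, so that the $S$-matrix depends on~$\tau$, and they left open
how to obtain a Verlinde formula from it.  The modular side has since
been developed much further.  Using Zwegers' completions~\cite{Z} and
character formulas of Gorelik and Kac~\cite{GK}, Kac and
Wakimoto~\cite{KW3} treated tame modules over the affinizations of basic
Lie superalgebras.  Integrable $\widehat{s\ell}(m|1)$-modules were
described by Gorelik and Serganova~\cite{GS}.

Less is known about fusion.  Creutzig and Ridout proposed reading the
Mordell integrals as integrals over a continuous family of characters,
and inserting the resulting kernel in the Verlinde formula
(see~\cite{CR,AC}).  That this computes the actual tensor product has
been proved in examples of low rank, notably
$\widehat{g\ell}(1|1)$~\cite{CMY} and the admissible
$\widehat{s\ell}(2)$ and $N=2$ models~\cite{C,NORW}.  The proofs use
detailed knowledge of the particular category.  As far as we know, the
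fusion ring had not been determined even for $\widehat{s\ell}(2|1)$ at a
general positive integer level.

In this paper, $\g$ is any simple Lie superalgebra that has a
nondegenerate Killing form and isotropic roots.  (Without isotropic
roots, the models are rational.)  We list these together with the dual
Coxeter number and a distinguished simple ideal $\g_+$ of the even part:
\begin{equation*}
\begin{array}{c|ccccc}
\g& s\ell(m|n)&osp(m|2n)&osp(m|2n)&F(4)&G(3)\\
&m>n&m>2n+2&2\leq m<2n+2&&\\ \hline
\g_+&s\ell(m)&so(m)&sp(2n)&so(7)&G_2\\
h^\vee&m-n&m-2n-2&n+1-\frac m2&3&2
\end{array}
\end{equation*}
We fix a positive integer $k$ and set $\ell=k+h^\vee$.  Let $L$ be the
simple affine vertex superalgebra of $\g$ in which $\widehat\g_+$ has
level~$k$.  Let $\cC$ be the category of \emph{ordinary} $L$-modules:
finitely generated modules on which the Cartan subalgebra $\h\subset\g$
is diagonalizable and $L_0$ has finite-dimensional generalized
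eigenspaces, with the spectrum bounded from below.  We write $K(\cC)$
for its Grothendieck group, with parity reversal acting as $-1$, and
$R(\g)$ for the ring of supercharacters of finite-dimensional
$\g$-modules.

Let $Q$ be the coroot lattice of $\g_+$ and
$\epsilon(\gamma)=e^{2i\pi(\rho,\gamma)}=\pm1$.  For a function $f$ on
$\h$ with $\nabla^2f=-4\pi^2c\,f$, we define the \emph{Appell sum}
\begin{equation}\label{appell}
\cA[f](\tau,z)=q^{\frac c{2\ell}}\sum_{\gamma\in Q}\epsilon(\gamma)\,
q^{\frac\ell2(\gamma,\gamma)}e^{2i\pi\ell(\gamma,z)}f(z+\tau\gamma),
\end{equation}
and extend $\cA$ linearly to finite sums of such eigenfunctions.  This
applies to $f=Ds$, where $D$ is the Weyl superdenominator and
$s\in R(\g)$.  We write $\cN_M$ for the numerator of the supercharacter
of $M$, see~\eqref{numerator}.

An \emph{isotropic set} is an ordered, possibly empty, set $B$ of
linearly independent, pairwise orthogonal isotropic roots.  We put
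\begin{equation*}
\h_B=B^\perp/\oC B,\quad Q_B=Q\cap B^\perp,\quad
\oX_B=\{\nu\in\h_B\mid(\nu-\rho,\gamma)\in\oZ\text{ for all }
\gamma\in Q_B\}.
\end{equation*}
Thus $\oX_B/\ell Q_B$ is a finite union of affine spaces.  Let $\Res_B$
be the iterated residue along the hyperplanes $(\beta,z)=0$,
$\beta\in B$, and let $D_B=\Res_BD$.  Both $D_B$ and the restriction of
any $s\in R(\g)$ to $B^\perp$ are functions on~$\h_B$.

\begin{Thm}\label{thm:ring}
\textup{(i)} The category $\cC$ is rigid and braided, and its objects
have finite length.  Its simple objects are the modules $L(E)$, where
$E$ is a simple $k$-bounded $\g$-module.

\textup{(ii)} There is a surjective ring homomorphism
$\phi:R(\g)\to K(\cC)$ such that
\begin{equation}\label{char}
\cN_{\phi(s)}=\cA[Ds].
\end{equation}

\textup{(iii)} We have $\phi(s)=0$ if and only if the function
$(D_Bs)(\nu/\ell)$ vanishes on $\oX_B$ for every isotropic set~$B$.
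\end{Thm}

In particular, every irreducible numerator is a finite integral
combination of Appell sums, whether or not the module is tame.  For
$s\ell(m|n)$ with $k\geq n$, part (iii) says that $\phi(s)=0$ exactly
when $s$ vanishes on the diagonal matrices whose first $m$ eigenvalues
are distinct and have the same $\ell$th power
(Sec.~\ref{sec:examples}).

For a function $\Psi(\tau,z)$ with $z$ ranging over an $r$-dimensional
space, let
\begin{equation*}
\widetilde\Psi(\tau,z)=(-i\tau)^{-\frac r2}
e^{-i\pi\ell\frac{(z,z)}\tau}\,\Psi(-\tfrac1\tau,\tfrac z\tau)
\end{equation*}
be its $S$-transform.  Because $\widetilde\cN_M$ has poles, it is not a
combination of the theta series
\begin{equation*}
\Theta^B_\nu=\sum_{\gamma\in Q_B}\epsilon(\gamma)\,
q^{\frac{(\nu+\ell\gamma,\nu+\ell\gamma)}{2\ell}}e^{\nu+\ell\gamma},
\qquad\nu\in\oX_B.
\end{equation*}
But it has a canonical \emph{finite part} $(\,\cdot\,)^{\mathrm F}$ in
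the sense of Dabholkar, Murthy, and Zagier~\cite{DMZ}, and so do all its
residues.  The finite part and the integration contour in the next
theorem are defined in Sec.~\ref{sec:S}.

\begin{Thm}\label{thm:verlinde}
Let $M\in\cC$ and $[M]=\phi(s)$.  The meromorphic functions
\begin{equation*}
S^B_M(\nu)=\frac{i^{|B|}}{\ell^{\frac12\dim\h_B}\vol Q_B}\,
(D_Bs)\bigl(-\tfrac\nu\ell\bigr),\qquad\nu\in\oX_B,
\end{equation*}
are independent of the choice of $s$, and they are the kernels of the
$S$-transform:
\begin{equation}\label{S-kernel}
\bigl(\Res_B\widetilde\cN_M\bigr)^{\mathrm F}
=\int S^B_M(\nu)\,\Theta^B_\nu\,d\nu .
\end{equation}
The family $(S^B_M)_B$ determines $[M]$, and for all $M,N\in\cC$ and all
$B$, we have the Verlinde formula
\begin{equation}\label{verlinde}
S^B_{M\fus N}(\nu)\,S^B_L(\nu)=S^B_M(\nu)\,S^B_N(\nu).
\end{equation}
For simple $M$ and $N$, these equations determine all Jordan--H\"older
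multiplicities of $M\fus N$.
\end{Thm}

For Lie algebras, the multiplicativity of $\phi$ is tied to a vanishing
theorem in Lie algebra homology~\cite{Ku,T}.  We do not prove such a
theorem.  Instead, we show that \emph{derived} fusion with a Weyl module
multiplies numerators by a finite-dimensional supercharacter, and that
its homology functors are lax module functors over~$\cC$.  Since $\cC$
is rigid, each of them is then fusion with a fixed object.  No
description of blocks or projective objects of $\cC$ is needed.

Besides standard vertex algebra theory, we use the vacuum character
formula of~\cite{GK}, the constructions of tensor categories
in~\cite{H,CMOY}, and the recent rigidity theorem in~\cite{M}, which
extends the work of Etingof and Penneys~\cite{EP}.  Each is stated where
it is used.

\medskip\noindent\textbf{Plan of the paper.} \
Section~\ref{sec:appell} is analytic: we find the residues, the
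$S$-transform, and the expansions of Appell sums.  In
Sec.~\ref{sec:fusion}, we study the fusion product and construct~$\phi$
(Theorem~\ref{thm:operator}).  The two parts are combined in
Sec.~\ref{sec:proofs}, and examples are given in
Sec.~\ref{sec:examples}.  Appendix~\ref{app:roots} contains the facts we
need about root systems.  In Appendix~\ref{app:assoc}, we deduce
associativity of fusion in the super case from Huang's theorem.

\medskip\noindent\textbf{Notation.} \
We identify $\h$ with $\h^*$ by the invariant form for which the long
roots of $\g_+$ have square~$2$.  The real span of the roots is an
orthogonal sum $\h^+\oplus\h^-$, where $\h^+$ is spanned by $Q$ and is
positive definite, and $\h^-$ is negative definite.  We write
$\lambda_+$ for the first component of a weight~$\lambda$.  Let
$\Delta^+\subset\Delta$ be the positive roots, let $\sigma(\alpha)=\pm1$
for even and odd $\alpha$, and let
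$\rho=\frac12\sum_{\Delta^+}\sigma(\alpha)\alpha$.  Then
\begin{equation}\label{killing}
\sum_{\alpha\in\Delta^+}\sigma(\alpha)(\alpha,z)(\alpha,z')=h^\vee(z,z'),
\end{equation}
and hence $\ell(Q,Q)\subset\oZ$.  We set $q=e^{2i\pi\tau}$,
$e^\nu=e^{2i\pi(\nu,z)}$,
$D=\prod_{\Delta^+}(e^{\alpha/2}-e^{-\alpha/2})^{\sigma(\alpha)}$, and
\begin{equation}\label{numerator}
\cN_M=q^{\frac{(\rho,\rho)}{2\ell}}D\prod_{j\geq1}
\operatorname{sdet}_\g\bigl(1-q^je^{2i\pi\ad z}\bigr)\cdot
\operatorname{str}_M\bigl(q^{L_0}e^{2i\pi z}\bigr).
\end{equation}
This is the normalized supercharacter times the affine superdenominator.
The latter is a product of powers of theta and eta functions, with a
standard $S$-transform.  Residues are normalized as
$\Res_\beta\Psi=\bigl(2i\pi(\beta,z)\Psi\bigr)|_{(\beta,z)=0}$.

All modules are supermodules and all morphisms are even.  The category
$\Rep\g$ of finite-dimensional weight modules has enough projectives,
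and they form a tensor ideal.  We call $E\in\Rep\g$ \emph{$k$-bounded}
if $|(\eta,\alpha)|\leq k$ for all weights $\eta$ of $E$ and all roots
$\alpha$ of~$\g_+$.  The level-$k$ Weyl module induced from $E$ is
$\Ind E$, and $V=\Ind\oC$ is the universal affine vertex superalgebra.
If $E$ is simple with highest weight $\lambda$, then $L(E)$ is the
simple quotient of $\Ind E$, and
$h_E=(\lambda,\lambda+2\rho)/2\ell$ is its conformal weight.  In this
case, expanding $\sch E$ in Verma supercharacters shows that $D\sch E$
is an eigenfunction of $\nabla^2$ with $c=(\lambda+\rho,\lambda+\rho)$.

\section{Appell Sums}\label{sec:appell}

\subsection{Quasiperiodicity and residues}
We fix an isotropic set $B$.  By Lemma~\ref{lem:roots}(a), the rank of
$Q_B$ is $\dim\h^+-|B|$, which is the positive index of the real form
of~$\h_B$.  The real span $\h_B^+$ of $Q_B$ therefore has a negative
definite orthogonal complement~$\h_B^-$.  We write $z=x+y$ accordingly.
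Then $\oX_B=\Lambda_B+\oC\h^-_B$, where
$\Lambda_B=-\Lambda_B\subset\h_B^+$ is a coset of the lattice dual
to~$Q_B$.

Let $\cF_B$ be the span of those eigenfunctions of $\nabla^2$ on $\h_B$
that have the form $D_Bs$, where $s$ is a $Q_B$-periodic finite linear
combination of exponentials.  For $f\in\cF_B$, we define $\cA_B[f]$
by~\eqref{appell} with $Q$ replaced by~$Q_B$.  Away from the poles,
$f(z+\tau\gamma)$ grows at most exponentially in $\gamma$, so the series
converges.  By Lemma~\ref{lem:roots}(b), its poles are simple and lie on
the hyperplanes $(\beta,z)\in\oZ+\tau\oZ$ such that $B\cup\{\beta\}$ is
a larger isotropic set.  For $\gamma\in Q_B$, we have
$f(z+\gamma)=\epsilon(\gamma)f(z)$, and $\Psi=\cA_B[f]$ satisfies
\begin{equation}\label{quasi}
\Psi(z+\gamma)=\epsilon(\gamma)\Psi(z),\qquad
\Psi(z+\tau\gamma)=\epsilon(\gamma)\,q^{-\frac\ell2(\gamma,\gamma)}
e^{-\ell\gamma}\,\Psi(z).
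\end{equation}
The same holds for $\widetilde\Psi$.

\begin{Lemma}\label{lem:res}
Let $B'=B\cup\{\beta\}$ be isotropic and $f\in\cF_B$.  Then
$\Res_\beta f\in\cF_{B'}$, and
\begin{equation*}
\Res_\beta\cA_B[f]=\cA_{B'}[\Res_\beta f],\qquad
\Res_\beta\widetilde{\cA_B[f]}=i\,\widetilde{\cA_{B'}[\Res_\beta f]}.
\end{equation*}
\end{Lemma}
\begin{proof}
We may take $f$ to be an eigenfunction.  We choose linear coordinates
with $a=(\beta,z)$ and $\nabla^2=2\partial_a\partial_b+\nabla'^2$, where
$\partial_b$ is the derivative along $\beta$, and write
$f=a^{-1}f_{-1}+f_0+\cdots$.  At the orders $a^{-2}$ and $a^{-1}$, the
eigenvalue equation gives $\partial_bf_{-1}=0$ and
$\nabla'^2f_{-1}=-4\pi^2cf_{-1}$.  Hence the residue descends to
$\h_{B'}$ and has the same eigenvalue.  In~\eqref{appell}, only the
terms with $(\beta,\gamma)=0$ can have a pole along $(\beta,z)=0$, which
gives the first formula.  For the second, rescaling $z$ multiplies the
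residue by $\tau=i(-i\tau)$, and the dimension drops by two.
\end{proof}

\subsection{Integral representation of the $S$-transform}\label{sec:S}
It suffices to consider $\tau=it$ with $t>0$.  We assume that
$b=\im y/t$ is generic, in the sense that $(\beta,b-\mu/\ell)\notin\oZ$
for all $\mu\in\Lambda_B$ and all $\beta$ extending~$B$.  This excludes
a locally finite set of hyperplanes, because an isotropic root has a
nonzero component in~$\h_B^-$.  For a function $\Psi$ with the poles and
quasiperiodicity just described, its finite part is
\begin{equation*}
\Psi^{\mathrm F}=\sum_{\mu\in\Lambda_B}\Psi_\mu(y)\,e^\mu,\qquad
\Psi_\mu(y)=\frac1{\vol Q_B}\int_{\h_B^+/Q_B-\tau\mu/\ell}
\Psi(x+y)\,e^{-2i\pi(\mu,x)}\,dx,
\end{equation*}
where $\vol Q_B$ is the covolume.  The $\mu$-dependent contour is the
one used in~\cite{DMZ}.  If $\Psi$ has no poles, then
$\Psi^{\mathrm F}=\Psi$.

The integral in~\eqref{S-kernel} is over $\nu=\mu+\xi$.  We sum over
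$\mu\in\Lambda_B/\ell Q_B$ and integrate over $\xi\in-\ell b+i\h_B^-$
with the Euclidean measure.  On this contour, $\Theta^B_\nu$ has
Gaussian decay.

\begin{Lemma}\label{lem:S}
For $f\in\cF_B$ and $r=\dim\h_B$,
\begin{equation*}
\bigl(\widetilde{\cA_B[f]}\bigr)^{\mathrm F}
=\frac{\ell^{-r/2}}{\vol Q_B}\int
f\bigl(-\tfrac\nu\ell\bigr)\,\Theta^B_\nu\,d\nu .
\end{equation*}
This vanishes identically if and only if $f(\nu/\ell)=0$ on~$\oX_B$.
\end{Lemma}
\begin{proof}
Let $f$ be an eigenfunction and $\Psi=\widetilde{\cA_B[f]}$.  Completing
the square gives
\begin{equation*}
\Psi(z)=t^{-\frac r2}\sum_{\gamma\in Q_B}\epsilon(\gamma)G(z-\gamma),
\qquad
G(z)=e^{-\frac{\pi c}{\ell t}}e^{-\frac{\pi\ell}t(z,z)}f(z/\tau).
\end{equation*}
For $u\in\h_B^+$ and $v\in\h_B^-$, we set
$g(u,v)=f\bigl(-\frac\mu\ell+\frac{y+u+v}\tau\bigr)$.  Unfolding the sum
over $\gamma$, we find
\begin{equation}\label{unfold}
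\Psi_\mu(y)=\frac{t^{-r/2}}{\vol Q_B}\,q^{\frac{(\mu,\mu)}{2\ell}}
e^{-\frac{\pi\ell}t(y,y)}\,e^{-\frac{\pi c}{\ell t}}
\int_{\h_B^+}e^{-\frac{\pi\ell}t|u|^2}g(u,0)\,du .
\end{equation}
The argument of $f$ in $g$ has the constant real part $b-\mu/\ell$.  By
genericity, the denominators of $f$ are bounded away from zero there.
Hence $g$ is smooth, and all its derivatives grow at most exponentially.
In terms of the Euclidean Laplacians,
$(\nabla_u^2-\nabla_v^2)g=4\pi^2ct^{-2}g$.

We now use a heat-kernel form of \'Asgeirsson's mean value theorem.  Let
$p=t/4\pi\ell$ and
$J(w)=\bigl(e^{w\nabla^2_u}e^{(p-w)\nabla^2_v}g\bigr)(0,0)$ for
$0\leq w\leq p$.  Then $J'=4\pi^2ct^{-2}J$, and therefore
$J(p)=e^{\pi c/\ell t}J(0)$.  With $r_\pm=\dim\h_B^\pm$, this reads
\begin{equation*}
e^{-\frac{\pi c}{\ell t}}\int_{\h_B^+}e^{-\frac{\pi\ell}t|u|^2}g(u,0)\,du
=\Bigl(\frac t\ell\Bigr)^{\frac{r_+-r_-}2}
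\int_{\h_B^-}e^{\frac{\pi\ell}t(v,v)}g(0,v)\,dv .
\end{equation*}
We substitute this in~\eqref{unfold} and set $\xi=-\ell(y+v)/\tau$.
Then $dv=(t/\ell)^{r_-}d\xi$ and
$e^{\frac{\pi\ell}t((v,v)-(y,y))}=q^{(\xi,\xi)/2\ell}e^\xi$, which gives
\begin{equation*}
\Psi_\mu(y)=\frac{\ell^{-r/2}}{\vol Q_B}\int_{-\ell b+i\h_B^-}
f\bigl(-\tfrac{\mu+\xi}\ell\bigr)\,
q^{\frac{(\mu+\xi,\mu+\xi)}{2\ell}}e^\xi\,d\xi .
\end{equation*}
This no longer involves $c$, so it holds for all $f\in\cF_B$.  Summing
over the cosets of $\ell Q_B$ gives the formula in the Lemma.

As a function of $\re y$, the last integral is the two-sided Laplace
transform of a continuous function with Gaussian decay.  It vanishes
only if $f(-(\mu+\xi)/\ell)$ vanishes on the contour, and hence for all
$\xi\in\oC\h_B^-$.
\end{proof}

\begin{Lemma}\label{lem:vanish}
For $s\in R(\g)$, we have $\cA[Ds]=0$ if and only if
$(D_Bs)(\nu/\ell)=0$ on $\oX_B$ for all~$B$.
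\end{Lemma}
\begin{proof}
If $\cA[Ds]=0$, then every $\cA_B[D_Bs]$ vanishes by
Lemma~\ref{lem:res}, and Lemma~\ref{lem:S} applies.  Conversely, we show
that $\Psi=\cA_B[D_Bs]$ vanishes by descending induction on~$|B|$.  If
$\beta$ extends $B$, then $\Res_\beta\Psi=0$ by induction.  By
Lemma~\ref{lem:roots}(a), there is $\gamma\in Q_B$ with
$(\beta,\gamma)=1$, so~\eqref{quasi} excludes all the poles
$(\beta,z)\in\oZ+\tau\oZ$.  Thus $\Psi$ is holomorphic, and
$\widetilde\Psi=\widetilde\Psi^{\mathrm F}=0$ by Lemma~\ref{lem:S}.
\end{proof}

\subsection{Series expansions}
We expand numerators and Appell sums in the domain where
$0<\im(\alpha,z)<\im\tau$ for all $\alpha\in\Delta^+$.  For a series of
the form
\begin{equation}\label{heat}
\Psi=\sum_\nu a_\nu\,q^{\frac{(\nu,\nu)}{2\ell}}e^\nu,
\qquad\text{we set}\qquad\num(\Psi)=\sum_\nu a_\nu e^\nu .
\end{equation}
The formal sum $\num(\Psi)$ determines $\Psi$, and it can be multiplied
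by elements of~$R(\g)$.

\begin{Lemma}\label{lem:expand}
\textup{(a)} For $s\in R(\g)$, the series $\cA[Ds]$ has the
form~\eqref{heat}, and $\num(\cA[Ds])=s\cdot\num(\cA[D])$.

\textup{(b)} If $E$ is simple and $k$-bounded, then
$\cA[D\sch E]=q^{h_E+\frac{(\rho,\rho)}{2\ell}}\bigl(D\sch E+O(q)\bigr)$.
\end{Lemma}
\begin{proof}
Let $s=\sch E$ with $E$ simple.  Let
$\iota_\gamma(Ds)=\sum b_\nu e^\nu$ be the Fourier expansion of $Ds$
valid at $z+\tau\gamma$.  Then $(\nu,\nu)=c$ whenever $b_\nu\neq0$, and
the $\gamma$th term in~\eqref{appell} is
\begin{equation*}
\epsilon(\gamma)\sum_\nu b_\nu\,
q^{\frac{(\nu+\ell\gamma,\nu+\ell\gamma)}{2\ell}}e^{\nu+\ell\gamma}.
\end{equation*}
By~\eqref{killing}, its order in $q$ exceeds $c/2\ell$ by at least
\begin{equation}\label{order}
\tfrac k2(\gamma,\gamma)+\min_\eta(\eta,\gamma)+\omega(\gamma),\qquad
\omega(\gamma)=\sum_{\alpha\in\Delta^+}\sigma(\alpha)
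\binom{|(\alpha,\gamma)|}2,
\end{equation}
where $\eta$ ranges over the weights of $E$.  This tends to infinity
with $\gamma$.  Hence the sum
$\num(\cA[Ds])=\sum_\gamma\epsilon(\gamma)e^{\ell\gamma}\iota_\gamma(Ds)$
is finite in each coefficient, and (a) follows from
$\iota_\gamma(Ds)=s\,\iota_\gamma(D)$.

The Voronoi cell of $Q$ is given by $|(x,\alpha)|\leq1$ for the roots
$\alpha$ of~$\g_+$.  If $E$ is $k$-bounded, then $\eta_+/k$ lies in this
cell, so $\frac k2(\gamma,\gamma)+(\eta,\gamma)\geq0$.  Also,
$\omega(\gamma)\geq1$ for $\gamma\neq0$ by Lemma~\ref{lem:roots}(c).
This proves~(b).
\end{proof}

\section{Fusion with Weyl Modules}\label{sec:fusion}

\subsection{Modules and fusion products}
Let $\cO$ be the abelian category of level-$k$ $\widehat\g$-modules on
which $\h$ is diagonalizable, and which are sums of finite-dimensional
generalized $L_0$-eigenspaces $X_{[h]}$ with $h$ in finitely many sets
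$h_0+\oZ_{\geq0}$.  The contragredient of $X$ is~$X'$.  We set
$\uu=t^{-1}\g[t^{-1}]$ and $\overline X=X/\uu X$, and use the full
subcategories $\cW\subset\cP\subset\cK\subset\cO$ defined as follows.
\begin{itemize}
\item $\cK$: the space $\overline X$ is finite-dimensional.  These are
the finitely generated, or equivalently $C_1$-cofinite, modules.  The
category $\cC$ consists of the $L$-modules in~$\cK$.
\item $\cP$: all $H_j(\uu,X)$ are finite-dimensional.  If two terms of a
short exact sequence are in $\cP$, then so is the third.
\item $\cW$: the module $X\in\cK$ is free over $U(\uu)$.  Equivalently,
$H_1(\uu,X)=0$, or $X$ has a finite filtration with Weyl quotients.
This class is closed under extensions and kernels of surjections.
\end{itemize}
Any $X\in\cK$ is a quotient of a module in $\cW$, obtained by inducing a
finite-dimensional generating $\g[t]$-submodule.  Hence every $X\in\cP$
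has a left resolution by modules in~$\cW$.

By the Sugawara formula, $2\ell L_0$ acts on $\overline X$ as the
Casimir element of~$\g$.  Dimension shifting in each bounded range of
degrees extends this to all $H_j(\uu,X)$.  Therefore,
\begin{equation}\label{casimir}
\text{a simple $\g$-module $F$ can occur in $H_j(\uu,X)$ only in degree
$h_F$.}
\end{equation}
Let $\nn=\mathfrak n^-\oplus\uu$.  By the Hochschild--Serre spectral
sequence and the Casselman--Osborne lemma, a weight $\eta$ can occur in
$H_*(\nn,X)$ only in degree $(\eta,\eta+2\rho)/2\ell$.  Each weight
space of $H_*(\nn,X)$ is thus finite-dimensional.  The Euler--Poincar\'e
principle shows that $\cN_X$ has the form~\eqref{heat}, with
\begin{equation}\label{euler}
\num(X):=\num(\cN_X)=e^\rho\sum_j(-1)^j\sch H_j(\nn,X).
\end{equation}

For $X,Y\in\cK$, the fusion product $X\fus Y\in\cK$ is the target of the
universal intertwining operator.  It makes $\cK$ a monoidal category
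with unit $V$ (Appendix~\ref{app:assoc}).  We place modules $X$, $Y$,
$Z$ at the points $1$, $0$, $\infty$ and let
$\gout=\g[t^{\pm1},(t-1)^{-1}]$.  The standard description of
intertwining operators as conformal blocks~\cite{HLZ,KL} is
\begin{equation}\label{blocks}
\Hom(X\fus Y,Z')=\Hom_{\gout}(X\otimes Y\otimes Z,\oC).
\end{equation}
The product $\fus$ is right exact by its universal property.

If $X$ or $Y$ is an $L$-module, then so is $X\fus Y$.  Indeed, a matrix
element with a vector of $\ker(V\to L)$ inserted at $t$ is a rational
function of $t$ whose expansion at one puncture is zero.  In particular,
the fusion products over $V$ and over $L$ agree on~$\cC$.

\subsection{Weyl-filtered modules}
The next lemma does not use associativity.  Its analogue for Lie
algebras at negative level is in~\cite{KL}.  We write $E_{(1)}$ for $E$
with $\g[t^{-1}]$ acting by evaluation at $t=1$.

\begin{Lemma}\label{lem:weyl}
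Let $X,Y\in\cW$.

\textup{(a)} We have $X\fus Y\in\cW$, and $\overline{X\fus Y}$ has the
same composition factors as $\overline X\otimes\overline Y$.

\textup{(b)} On $\cW$, the product $\fus$ is exact in each variable.

\textup{(c)} For $E\in\Rep\g$, there is an isomorphism of $\g$-modules
$\overline{\Ind E\fus Y}\cong H_0(\uu,E_{(1)}\otimes Y)$, natural
in~$Y$.
\end{Lemma}
\begin{proof}
We first construct truncated projective modules, as in~\cite{RW}.  Let
$\cO_h\subset\cO$ be defined by $\re L_0\geq h$, with $h$ so small that
all the fusion products under consideration are in~$\cO_h$.  Let $F$ be
a simple $\g$-module with projective cover~$P$.  In
$U(\g[t])\otimes_{U(\g)}P$, we factor out the $t$-degrees greater than
$\max(0,\re h_F-h)$, and then induce to~$\widehat\g$.  The result has a
grading operator $d$ with $d|_P=h_F$ such that $L_0-d$ is an
endomorphism.  Let $T_F$ be the generalized kernel of $L_0-d$, a direct
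summand.  Then $T_F$ is filtered by Weyl modules induced from
\emph{projective} $\g$-modules, and
\begin{equation*}
\Hom(U,T_F')=\Hom(T_F,U')=\Hom_\g(P,U'_{[h_F]}),\qquad U\in\cO_h.
\end{equation*}
These functors of $U$ are exact.  Their dimensions on simple modules
form a unitriangular matrix with respect to the conformal weight.  They
therefore detect nonzero objects of $\cO_h$, and their dimensions
determine the graded dimension of~$U$.

By partial fractions and the PBW theorem,
\begin{equation*}
\Ind E_1\otimes\Ind E_2\otimes\Ind E_3
=U(\gout)\otimes_{U(\g)}(E_1\otimes E_2\otimes E_3).
\end{equation*}
If $E_3$ is projective, this module is projective among the
$\gout$-modules that are unions of objects of $\Rep\g$.  Hence, for
$Z=T_F$ or $Z=\Ind P$, the filtration of $X\otimes Y\otimes Z$ splits,
and
\begin{equation}\label{split}
X\otimes Y\otimes Z\cong U(\gout)\otimes_{U(\g)}
(\overline X\otimes\overline Y\otimes\overline Z)
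\end{equation}
is projective.  So the right-hand side of~\eqref{blocks} with $Z=T_F$ is
exact in $X$ and in $Y$, which proves~(b).

By~\eqref{blocks} and~\eqref{split}, the modules $U=X\fus Y$ and
$U=V\fus\Ind(\overline X\otimes\overline Y)
=\Ind(\overline X\otimes\overline Y)$ give the same
$\dim\Hom(U,Z')$.  Taking $Z=T_F$ shows that they have the same graded
dimension.  Next,
\begin{equation}\label{top}
\Hom\bigl(U,(\Ind E_3)'\bigr)=\Hom_\g(\overline U\otimes E_3,\oC),
\end{equation}
so taking $Z=\Ind P$ shows that the two spaces $\overline U$ have the
same composition factors.  By~\eqref{casimir}, these lie in the same
degrees.  A graded surjection
$U(\uu)\otimes\overline{X\fus Y}\to X\fus Y$ is therefore bijective,
which proves~(a).

Finally, the $\gout$-module $\Ind E\otimes\Ind E_3$, placed at $1$ and
$\infty$, is induced from $\g[t^{-1}]$.  For $X=\Ind E$ and
$Z=\Ind E_3$, the right-hand side of~\eqref{blocks} is thus
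$\Hom_\g(H_0(\uu,E_{(1)}\otimes Y)\otimes E_3,\oC)$.  Comparing
with~\eqref{top} for all $E_3$ gives~(c).
\end{proof}

\subsection{Finiteness and rigidity}
The subalgebra of $L$ generated by $\g_+$ is the integrable vacuum
module~\cite{KW2}.  Hence every $L$-module is
$\widehat\g_+$-integrable, and its lowest $L_0$-eigenspaces are
$k$-bounded.  Since $\h^-$ is negative definite, a simple $\g$-module
$F$ with highest weight $\lambda$ satisfies
\begin{equation}\label{upper}
2\ell\re h_F\leq|\lambda_++\rho_+|^2+C,
\end{equation}
where $C$ depends only on the coset of $\lambda$ modulo the root
lattice.  In particular, \emph{the conformal weights of $k$-bounded
simple modules in a given coset have real parts bounded from above}.

\begin{Lemma}\label{lem:rigid}
The objects of $\cC$ have finite length, $\cC\subset\cP$, and $\cC$ is a
rigid braided category.
\end{Lemma}
\begin{proof}
The weights of $N\in\cC$ lie in finitely many cosets.  Let $h_{\max}$ be
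the corresponding upper bound.  Every nonzero subquotient of $N$ is
nonzero in some degree with $\re h\leq h_{\max}$.  These degrees span a
finite-dimensional space, so $N$ has finite length.

Translation by $Q$ preserves the multiplicities of the pairs (weight
$\eta$, degree $h$) in $N$ and fixes $h-|\eta_+|^2/2k$.  Hence
$|\eta_+|^2\leq2k\re h+C'$.  If $F$ occurs in $H_j(\uu,N)$, its highest
weight differs by at most $j$ roots from a weight of $N$ in a degree not
exceeding~$h_F$.  For fixed $j$, inequality~\eqref{upper} then gives
\begin{equation*}
2\ell\re h_F\leq2k\re h_F+O\bigl(1+|\re h_F|^{1/2}\bigr).
\end{equation*}
Since $\ell>k$, the degree is bounded, and $N\in\cP$.

By~\cite[Theorem~2.25]{CMOY}, the $C_1$-cofinite grading-restricted
generalized modules over a vertex operator superalgebra form a braided
tensor category, with the structure of~\cite{HLZ}, provided they are
closed under contragredients.  This holds for $L$, because the above
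proof of finite length applies equally to generalized weight modules.
The weight modules are closed under subquotients, contragredients, and
fusion.  Thus $\cC$ is an abelian braided category with simple unit
$L\cong L'$.

We now use~\cite[Theorem~1.1]{M}: in an abelian pivotal braided
r-category with simple unit $\mathbf 1$ and duality $X\mapsto X'$, an
object $X$ is rigid if
$\dim\Hom(X'^{\otimes n}\otimes X^{\otimes n},\mathbf 1)<n!$ for
some~$n$.  The category $\cC$ is an r-category because
$\Hom(X\fus Y,L)=\Hom(X,Y')$, and the twist $e^{2i\pi L_0}$ makes it
pivotal.  Since $L\subset V'$, Eq.~\eqref{top} gives
$\dim\Hom(U,L)\leq\dim\overline U$.  We write $X$ and $X'$ as quotients
of $W_1,W_2\in\cW$.  By Lemma~\ref{lem:weyl}(a), the dimension in
question is at most $(\dim\overline W_1\dim\overline W_2)^n$, which is
less than $n!$ for large~$n$.
\end{proof}

Consequently, $\fus$ is exact on $\cC$ and $K(\cC)$ is a ring.  The
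supercharacters of simple modules, taken up to parity, are linearly
independent, so $\num$ is injective on~$K(\cC)$.

\subsection{Derived fusion}
Let $\cD$ be the derived category of complexes
$\cdots\to C_1\to C_0\to\cdots$ in $\cW$ that are bounded on the right.
Given a surjection $Y\to W$ with $Y\in\cO$ and $W\in\cW$, there is a map
$W_1\to Y$ with $W_1\in\cW$ whose composite with it is surjective.
Hence $\cD$ is a full subcategory of
$D^-(\cO)$~\cite[Theorem~12.1]{Ke}, and it contains~$\cP$.

An acyclic complex in $\cD$ has its cycles in $\cW$.  By
Lemma~\ref{lem:weyl}(a,b), termwise fusion therefore defines a monoidal
structure $\dfus$ on $\cD$, with unit~$V$.  For $N,M\in\cC$, the complex
$N\dfus M$ lies in nonnegative degrees and has $H_0=N\fus M\in\cP$.
This gives morphisms
\begin{equation*}
\pi_{N,M}:N\dfus M\to N\fus M .
\end{equation*}
They are natural and associative, because a morphism from such a complex
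to a module is determined by its effect on~$H_0$.

We fix $E\in\Rep\g$ and, for $N\in\cC$, set
\begin{equation*}
G(N)=\Ind E\dfus N,\qquad\Phi_j(N)=H_j(G(N)).
\end{equation*}

\begin{Lemma}\label{lem:module}
For all $j$, we have $\Phi_j(N)\in\cC$ and
$\Phi_j(N)\cong\Phi_j(L)\fus N$.
\end{Lemma}
\begin{proof}
We use induction on $j$; all $\Phi_j$ with $j<0$ are zero.  The lower
homology of $G(N)$ is in $\cC\subset\cP$.  By the two-out-of-three
property, the $j$-cycles of any complex in $\cW$ representing $G(N)$ are
in $\cP$.  Hence $\Phi_j(N)\in\cK$.

By right exactness, the K\"unneth map
$H_i(C)\fus H_{i'}(C')\to H_{i+i'}(C\fus C')$ is defined, and natural in
both complexes, whenever the cycles involved are finitely generated.  We
compose it with $H_j(\Pi_{N,M})$, where
$\Pi_{N,M}=1\dfus\pi_{N,M}:G(N)\dfus M\to G(N\fus M)$, and obtain
natural maps
\begin{equation*}
\lambda_{N,M}:\Phi_j(N)\fus M\to\Phi_j(N\fus M),\qquad N,M\in\cC.
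\end{equation*}
For $U,A\in\cW$ and morphisms $c:U[j]\to G(N)$ and $a:A\to M$,
naturality of the K\"unneth map gives
\begin{equation}\label{lax}
\lambda_{N,M}\circ\bigl(H_j(c)\fus a\bigr)
=H_j\bigl(\Pi_{N,M}\circ(c\dfus a)\bigr).
\end{equation}
We can choose $H_j(c)$ and $a$ to be surjective, so~\eqref{lax}
characterizes~$\lambda$.  Applying it again with $c$ replaced by
$\Pi_{N,M}\circ(c\dfus a)$, and using associativity of $\pi$, we find
\begin{equation}\label{lax-assoc}
\lambda_{N\fus M,M_1}\circ(\lambda_{N,M}\fus1)=\lambda_{N,M\fus M_1}.
\end{equation}

Now let $a$ be the projection $V\to L$.  With $N\fus L$ identified with
$N$, Eq.~\eqref{lax} shows that the composite
\begin{equation*}
\Phi_j(N)=\Phi_j(N)\fus V\xrightarrow{1\fus a}\Phi_j(N)\fus L
\xrightarrow{\lambda_{N,L}}\Phi_j(N)
\end{equation*}
is the identity.  The first arrow is surjective, so it is an
isomorphism.  Hence $\Phi_j(N)$ is an $L$-module, and $\lambda_{N,L}$ is
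the unit constraint of~$\cC$.

Thus $\Phi_j$ is a lax module endofunctor of~$\cC$.  Over a rigid
category, such a functor is strong (cf.~\cite{DSS}).  Explicitly,
\begin{equation*}
\Phi_j(N)\xrightarrow{\mathrm{coev}}\Phi_j(N)\fus N'\fus N
\xrightarrow{\lambda\fus1}\Phi_j(N\fus N')\fus N
\xrightarrow{\mathrm{ev}}\Phi_j(L)\fus N
\end{equation*}
is inverse to $\lambda_{L,N}$, by naturality, Eq.~\eqref{lax-assoc}, and
the zigzag identities.
\end{proof}

Let $W_\bullet\to N$ be a resolution in~$\cW$.  Both
$\Ind E\fus W_\bullet$ and $E_{(1)}\otimes W_\bullet$ are complexes of
free $U(\uu)$-modules.  By Lemma~\ref{lem:weyl}(c), their
$\uu$-coinvariants are isomorphic complexes of $\g$-modules.  For
$\mathfrak m=\uu$, and hence also for $\mathfrak m=\nn$, we therefore
have a spectral sequence
\begin{equation}\label{ss}
\mathsf E^2_{ij}=H_i(\mathfrak m,\Phi_j(N))\ \Longrightarrow\
H_{i+j}(\mathfrak m,E_{(1)}\otimes N),
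\end{equation}
whose differentials commute with~$L_0$.

To study the limit, we filter the Chevalley complex
$E\otimes\Lambda\mathfrak m\otimes N$ by the degree in
$\Lambda\mathfrak m\otimes N$.  We use the $L_0$-degree for $\uu$ and
the principal degree for~$\nn$.  The filtration is exhaustive and
bounded from below, and the part of the differential that acts on $E$
strictly lowers it.  This gives a second spectral sequence
\begin{equation}\label{ss2}
E\otimes H_j(\mathfrak m,N)\ \Longrightarrow\
H_j(\mathfrak m,E_{(1)}\otimes N).
\end{equation}
Both sequences are $\h$-equivariant, and $\g$-equivariant for
$\mathfrak m=\uu$.

\begin{Lemma}\label{lem:bounded}
We have $\Phi_j(L)=0$ for all sufficiently large~$j$.
\end{Lemma}
\begin{proof}
We take $\mathfrak m=\uu$ and $N=L$.  A composition factor $F$ of
$H_j(\uu,L)$ has $h_F\geq j$ and weights in the root lattice.
By~\eqref{upper}, its highest weight satisfies $|\lambda_+|\to\infty$ as
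$j\to\infty$.  The module $F$ is a quotient of
$\Lambda\g_{\bar1}\otimes F_0$, where $F_0$ is the simple
$\g_{\bar0}$-module with highest weight~$\lambda$.  So all $\g_+$-highest
weights of $E\otimes F$ lie within a bounded distance of~$\lambda_+$.
By~\eqref{ss2}, there is $j_0$ such that $H_j(\uu,E_{(1)}\otimes L)$ has
no $k$-bounded composition factor for $j\geq j_0$.

Let $h(j)$ be the least real part of an $L_0$-eigenvalue on $\Phi_j(L)$,
with $h(j)=+\infty$ if this module is zero.  Suppose that $j\geq j_0$
and $\Phi_j(L)\neq0$.  A lowest eigenspace of $\Phi_j(L)$ is $k$-bounded
and embeds in $\mathsf E^2_{0j}$, so it cannot survive in~\eqref{ss}.
It is hit by a differential from $\mathsf E^r_{r,j-r+1}$ for some
$r\geq2$.  All degrees in that term have real part at least
$h(j-r+1)+r$.  Therefore,
\begin{equation*}
h(j)-j>h(j')-j'\qquad\text{for some }j'<j.
\end{equation*}
By induction, $h(j)-j$ is bounded from below.  On the other hand, the
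weights of all the $\Phi_j(L)$ lie in the same finitely many cosets, so
the finite values of $h(j)$ are bounded from above.  Only finitely many
$\Phi_j(L)$ can thus be nonzero.
\end{proof}

\begin{Thm}\label{thm:operator}
The assignment $\sch E\mapsto\sum_j(-1)^j[\Phi_j(L)]$ defines a ring
homomorphism $\phi:R(\g)\to K(\cC)$, and
\begin{equation}\label{operator}
\num\bigl(\phi(s)\cdot[N]\bigr)=s\cdot\num(N),\qquad N\in\cC.
\end{equation}
\end{Thm}
\begin{proof}
The sum is finite by Lemma~\ref{lem:bounded}.  By
Lemma~\ref{lem:module}, its product with $[N]$ is
$\sum_j(-1)^j[\Phi_j(N)]$.  For $\mathfrak m=\nn$, the initial terms
of~\eqref{ss} and~\eqref{ss2} have finite total dimension in each
weight.  Comparing Euler characteristics and using~\eqref{euler} gives
\begin{equation*}
\sum_j(-1)^j\,\num(\Phi_j(N))=\sch E\cdot\num(N).
\end{equation*}
Since $\num$ is injective, the case $N=L$ shows that $\phi$ is well
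defined, additive, and unital, and~\eqref{operator} follows.  Finally,
$\num(\phi(s)\phi(s'))=ss'\,\num(L)=\num(\phi(ss'))$.
\end{proof}

\section{Characters and the Verlinde Formula}\label{sec:proofs}

\subsection{The vacuum character}
We choose simple roots of $\g$ that contain a maximal isotropic set~$B$,
and let $W_+$ be the Weyl group of~$\g_+$.  Gorelik and Kac~\cite{GK}
proved the Kac--Wakimoto formula for maximally atypical integrable
modules with $h^\vee\neq0$.  For the vacuum module, it reads
\begin{equation*}
\widehat R\,e^{\widehat\rho}\operatorname{ch}L
=\sum_{w\in W_+\ltimes Q}\operatorname{sgn}(w)\,
w\Bigl(\frac{e^{k\Lambda_0+\widehat\rho}}
{\prod_{\beta\in B}(1+e^{-\beta})}\Bigr),
\end{equation*}
where $\widehat R$ is the affine Weyl denominator.  The sum over $W_+$
is evaluated by the denominator identity for $\g$~\cite{KW1,G}.  What
remains is the sum of the $Q$-translates of
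$R\,e^{k\Lambda_0+\widehat\rho}$, with $R$ the Weyl denominator of~$\g$.

To pass to supercharacters, we divide by $\widehat Re^{\widehat\rho}$,
which is translation invariant, and shift $z$ by an element $z_0$ with
$e^{2i\pi(\alpha,z_0)}=\sigma(\alpha)$ for all roots.  This shift
commutes with the level-$k$ translations, because $Q$ is spanned by even
roots.  The affine superdenominator is multiplied by $\epsilon(\gamma)$
under translation by $\gamma$, and we obtain
\begin{equation}\label{vacuum}
\cN_L=\cA[D].
\end{equation}

\subsection{Proof of Theorem~\ref{thm:ring}}
By~\eqref{operator}, \eqref{vacuum}, and Lemma~\ref{lem:expand}(a),
\begin{equation*}
\num(\phi(s))=s\cdot\num(\cA[D])=\num(\cA[Ds]),
\end{equation*}
which proves~\eqref{char}.

Every simple object of $\cC$ is $L(F)$ for a $k$-bounded~$F$.
Conversely, let $E$ be simple and $k$-bounded.  By
Lemma~\ref{lem:expand}(b), the graded supertrace of $\phi(\sch E)$ is
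$q^{h_E}(\sch E+O(q))$.  Comparing lowest terms, we find
\begin{equation}\label{triangular}
\phi(\sch E)=[L(E)]+\sum_Fa_F\,[L(F)],\qquad a_F\in\oZ.
\end{equation}
The sum is finite and ranges over $k$-bounded $F$ with weights in the
same coset as $E$ and $h_F-h_E\in\oZ_{>0}$.  In particular, $L(E)$
belongs to~$\cC$.  Together with Lemma~\ref{lem:rigid}, this proves~(i).

The conformal weights in the coset are bounded from above, so descending
induction in~\eqref{triangular} shows that every $[L(E)]$ is in the
image of~$\phi$.  This proves~(ii).  Part~(iii) follows
from~\eqref{char} and Lemma~\ref{lem:vanish}.\qed

\subsection{Proof of Theorem~\ref{thm:verlinde}}
By Theorem~\ref{thm:ring}(iii), the family $(S^B_M)_B$ depends only on
$[M]$ and determines it.  Equation~\eqref{S-kernel} follows
from~\eqref{char} and Lemmas~\ref{lem:res} and~\ref{lem:S}.

If $[M]=\phi(s)$, then $S^B_M(\nu)=s(-\nu/\ell)\,S^B_L(\nu)$.  If also
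$[N]=\phi(s')$, then $[M\fus N]=\phi(ss')$, which
gives~\eqref{verlinde}.  On a component of $\oX_B$ where $S^B_L$
vanishes identically, so does every~$S^B_M$.  Hence~\eqref{verlinde}
determines all the $S^B_{M\fus N}$, and with them $[M\fus N]$.

It remains to see that nothing is lost in letting parity reversal act
as~$-1$.  The sign $\sigma$ extends to a character of the root lattice.
For simple $M$ and $N$, the parity of a vector in $M\fus N$ is therefore
determined by its weight.  A simple module and its parity reversal thus
cannot both occur in $M\fus N$.\qed

\section{Examples}\label{sec:examples}

\subsection{The fusion ring of $\widehat{s\ell}(m|n)$}
Let $X_1,\dots,X_m$ and $Y_1,\dots,Y_n$ be the eigenvalues of
$e^{2i\pi z}$ on~$\oC^{m|n}$.  The condition with $B=\varnothing$ in
Theorem~\ref{thm:ring}(iii) says that $s$ vanishes on the set
\begin{equation}\label{variety}
X_1^\ell=\dots=X_m^\ell,\qquad X_i\neq X_j\text{ for }i\neq j.
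\end{equation}
Up to signs and permutations, any other $B$ imposes $X_i=Y_i$ for
$i\leq d$.  The condition for this $B$ is that $s$ vanish when
$X_{d+1},\dots,X_m$ are distinct and have equal $\ell$th powers.  Moving
along $\oC B$ changes $X_1,\dots,X_d$ arbitrarily and does not
change~$s$.  If $\ell\geq m$, we can reach~\eqref{variety} in this way.
Hence, \emph{for $k\geq n$, the fusion ring is the ring of restrictions
of supercharacters to the set~\eqref{variety}}.  For $k<n$, this set is
empty, and the residues carry all the information.

For maximal $B$, the set $\oX_B/\ell Q_B$ is finite
and~\eqref{S-kernel} is a finite sum with numerical coefficients.  If
$m-n\geq2$, restriction to $\h_B$ gives a homomorphism of $K(\cC)$ onto
the level-$k$ Verlinde ring of $s\ell(m-n)$.  On $R(\g)$, this
restriction is the map induced by the Duflo--Serganova
functor~\cite{DS}.

\subsection{The case of $\widehat{s\ell}(2|1)$}
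Here $\ell=k+1$.  We choose coordinates in which the two odd simple
roots take the values $u\pm v$.  Then
$D=(1-e^{2i\pi(v-u)})^{-1}-(1-e^{2i\pi(v+u)})^{-1}$, and
\begin{equation*}
\cA[D]=K_{2\ell}(\tau,-u,v)-K_{2\ell}(\tau,u,v),\qquad
K_{2\ell}(\tau,u,v)=\sum_{j\in\oZ}
\frac{q^{\ell j^2}e^{4i\pi\ell ju}}{1-q^je^{2i\pi(u+v)}},
\end{equation*}
where $K_{2\ell}$ is the higher-level Appell function of~\cite{STT}.
The set~\eqref{variety} consists of the lines $u=p/2\ell$ with
$p\in\oZ\setminus\ell\oZ$.  The Kac modules have the supercharacters
\begin{equation*}
s_{j,a}=2(\cos2\pi u-\cos2\pi v)\,\frac{\sin2\pi ju}{\sin2\pi u}\,
e^{2i\pi av},\qquad a\in\oC.
\end{equation*}
The classes $\Omega_{j,a}=\phi(s_{j,a})$, $1\leq j\leq k$, have
theta-functional numerators.  They correspond to the characters $\Omega$
of~\cite{STT} at integer level.  Multiplying functions on the above
lines gives
\begin{equation*}
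\Omega_{i,a}\,\Omega_{j,b}=\sum_{r=1}^kN_{ij}^r\bigl(\Omega_{r+1,a+b}
+\Omega_{r-1,a+b}-\Omega_{r,a+b+1}-\Omega_{r,a+b-1}\bigr).
\end{equation*}
Here $\Omega_{0,a}=\Omega_{k+1,a}=0$, a minus sign means parity
reversal, and the $N_{ij}^r$ are the fusion coefficients of
$\widehat{s\ell}(2)$ at level $k-1$, labeled by dimensions.

\section{Conclusions}

At integer level, the dependence of the $S$-matrix on $\tau$ found
in~\cite{STT} is no obstacle to a Verlinde formula.  The Casimir
equation turns the Mordell-type integral~\eqref{unfold} into an integral
over weights with a constant kernel.  The ratios of these kernels are
finite-dimensional supercharacters, exactly as for Lie algebras.

Our results give the composition factors of fusion products, but not
their decomposition into indecomposable modules.  We have not treated
$ps\ell(n|n)$, $osp(2n+2|2n)$, and $D(2|1;\alpha)$, whose Killing form is
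zero.  There, the estimate in Lemma~\ref{lem:rigid} must be replaced,
and $\omega(\gamma)$ can vanish for $\gamma\neq0$, which
changes~\eqref{triangular}.  Nor have we treated the fractional levels
of~\cite{STT}, where most highest-weight modules are not ordinary.
Lemma~\ref{lem:module} uses little beyond associativity, finiteness, and
rigidity, and we expect it to apply in those settings once these
properties are available.

\appendix

\section{Properties of the Root Systems}\label{app:roots}

For an isotropic set $B$, let $\Delta_B$ be the set of roots that are
orthogonal to $B$ and not in~$\pm B$.

\begin{Lemma}\label{lem:roots}
\textup{(a)} The map $Q\to\oZ^B$,
$\gamma\mapsto((\beta,\gamma))_{\beta\in B}$, is surjective.

\textup{(b)} We have $D_B=\pm\prod_{\alpha\in\Delta_B\cap\Delta^+}
(e^{\alpha/2}-e^{-\alpha/2})^{\sigma(\alpha)}$.  Its poles are simple
and lie on the hyperplanes $(\beta,z)\in\oZ$ with $\beta\in\Delta_B$
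isotropic.

\textup{(c)} The integer $\omega(\gamma)$ in~\eqref{order} is positive
for all nonzero $\gamma\in Q$.
\end{Lemma}
\begin{proof}
(a) In the classical cases, $B$ consists of roots
$\pm\varepsilon_i\pm\delta_j$ with no index repeated.  Let $\gamma_i$ be
the values on $\gamma$ of the standard weights of the defining
$\g_+$-module.  Then $Q$ consists of the integer vectors with zero sum
for $s\ell(m)$, with even sum for $so(m)$, and with no restriction for
$sp(2n)$.  In the first two cases, there are more than $n\geq|B|$
coordinates.  For $F(4)$ and $G(3)$, we have $|B|\leq1$, and each
isotropic root pairs to $1$ with a long root of~$\g_+$.

(b) For $|B|=d>0$, the set $\Delta_B$ is the root system of
$s\ell(m-d|n-d)$, $osp(m-2d|2n-2d)$, $s\ell(3)$, or $s\ell(2)$, with
Cartan subalgebra~$\h_B$.  In each of these, and in $\Delta$, distinct
positive isotropic roots are nonproportional.  The pole from a
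nonisotropic odd root $\alpha$ is canceled by the root~$2\alpha$.  So
the product has the stated poles.

Let $\beta\in\Delta_B$ be isotropic, with root vectors $e$ and $f$ for
$\pm\beta$.  We have $(\ad e)^2=0$, and $[e,f]$ acts invertibly on the
sum of the root spaces with $\alpha\in\Delta_B$ and $(\alpha,\beta)>0$.
Hence $\ad e$ is exact on this sum, and these roots split into pairs
$\{\alpha,\alpha+\beta\}$ of opposite parities.  The two factors of each
pair cancel up to a sign on $(\beta,z)=0$.  The formula for $D_B$
follows by induction on~$|B|$.

(c) Let $b(x)=\binom{|x|}2$ and
$\mu(\gamma)=\sum_{i<j}\min(|\gamma_i|,|\gamma_j|)$.  We have
$b(x+y)+b(x-y)=2b(x)+2b(y)+\min(|x|,|y|)$ and $b(2x)=4b(x)+|x|$.  For
$\g_+=s\ell(m)$, $so(m)$, and $sp(2n)$, respectively, we find
\begin{align*}
2\omega&=(m-n)\sum\gamma_i^2+n\sum|\gamma_i|
-\sum_{i<j}|\gamma_i-\gamma_j|\ \geq\ \sum|\gamma_i|,\\
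\omega&=(m-2n-2)\sum b(\gamma_i)+\mu(\gamma),\\
\omega&=(2n+2-m)\sum b(\gamma_i)+\mu(\gamma)+\sum|\gamma_i|.
\end{align*}
All three are positive.  In the second, we use that $\gamma$ has either
two nonzero coordinates or a single even one.

For the exceptional cases, we may take $\gamma$ dominant for~$\g_+$.
For any positive system containing the positive roots of $\g_+$, we then
have $\omega(\gamma)\geq\frac12h^\vee(\gamma,\gamma)-(\rho,\gamma)$.
This is positive if $\rho_+/h^\vee$ is interior to the Voronoi cell
of~$Q$.  We choose the positive system in which $\h^+$ dominates~$\h^-$.
For $F(4)$, with $\varepsilon_1>\varepsilon_2+\varepsilon_3$, this gives
$\rho_+=(\frac12,\frac32,\frac12)$, so $|(\rho,\alpha)|\leq2<3$ for all
roots $\alpha$ of~$\g_+$.  For $G(3)$, the vector $\rho_+$ is a short
root, so $|(\rho,\alpha)|\leq1<2$.
\end{proof}

\section{Associativity of Fusion in the Super Case}\label{app:assoc}

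Huang~\cite[Theorem~1.2]{H} proved that the $C_1$-cofinite
grading-restricted generalized modules over any vertex operator algebra
form a vertex tensor category.  In particular, fusion products exist,
products and iterates of intertwining operators converge, and the
associator is the unique isomorphism that takes the product of the
universal intertwining operators to their iterate.  The theorem is
stated for algebras rather than superalgebras.  We therefore apply it to
the even part $V^0$ of $V$, with fusion product $\fus_0$, and then
descend to~$V$.

\begin{Lemma}
Every $X\in\cK$ is $C_1$-cofinite over~$V^0$.
\end{Lemma}
\begin{proof}
It suffices to take $X=\Ind E$.  We write $a_j=at^j$ and use $\equiv$
for congruence modulo the span $C$ of all $w_{-1}X$ with $w\in V^0$ of
positive weight.  For odd $a,b\in\g$ and $m,n\geq1$,
\begin{multline}\label{bilinear}
(a_{-m}b_{-n}\mathbf 1)_{-1}=a_{-m}b_{-n}
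+\sum_{j\geq0}\tbinom{m+n+j-1}{m-1}\tbinom{-j-1}{n-1}a_{-m-n-j}b_j\\
-\sum_{j\geq0}\tbinom{m+n+j-1}{n-1}\tbinom{-j-1}{m-1}b_{-m-n-j}a_j .
\end{multline}
Negative even modes map $X$ into $C$, and nonnegative modes do not
increase the PBW length.  Hence every PBW monomial of length at least
two is congruent to a combination of shorter ones.  It remains to show
that $a_{-N}E\subset C$ for odd $a$ and large~$N$.

For $v\in E$ and $N=m+n$, Eq.~\eqref{bilinear} gives
\begin{equation}\label{reduce}
a_{-m}b_{-n}v\equiv(-1)^n\tbinom{N-1}{m-1}a_{-N}b_0v
-(-1)^m\tbinom{N-1}{n-1}b_{-N}a_0v .
\end{equation}
Let $e$ and $f$ be root vectors for an isotropic root and its negative,
with $[e_i,f_j]=h_{i+j}+ki\delta_{i+j,0}$.  The modes of $h$ commute
with those of $e$ and~$f$.  We apply $(e_{-2}f_{-p}\mathbf 1)_{-1}$ to
$e_{-2}v$.  With $N=p+4$ and $e_{-2}^2=0$, this gives
\begin{multline*}
0\equiv(-1)^p(N-1)\tbinom{p+1}2e_{-N}(2k-h_0)v\\
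+(-1)^p(p+1)\,e_{-p-2}e_{-2}f_0v-\tbinom{p+1}2f_{-p-2}e_{-2}e_0v .
\end{multline*}
Using~\eqref{reduce} and $h_0=e_0f_0+f_0e_0$, and dividing by
$(-1)^p(N-1)(p+1)$, we obtain
\begin{equation*}
e_{-N}\bigl(pk+(1-(-1)^p)\,e_0f_0\bigr)v\equiv0 .
\end{equation*}
For large $p$, the operator in parentheses is invertible on $E$, so
$e_{-N}E\subset C$.  The space $C$ is stable under $\g_{\bar0}$, and the
isotropic root vectors generate $\g_{\bar1}$ as a $\g_{\bar0}$-module.
\end{proof}

Let $X,Y\in\cK$.  The coefficients of an even $V$-intertwining operator
from $X\otimes Y$ to an object of $\cO$ span a $V$-submodule.  It is
$C_1$-cofinite over $V^0$~\cite{Mi}, and hence a quotient of
$X\fus_0Y$.  These quotients form a directed system that stabilizes in
each degree.  Its limit is the fusion product $X\fus Y\in\cK$.

We next show that the associator of $\fus_0$ descends.  Let first
$X,Y,Z\in\cW$, and let $T=T_F$ be as in the proof of
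Lemma~\ref{lem:weyl}.  Taking products and iterates of intertwining
operators at points with $|z_1|>|z_2|>|z_1-z_2|>0$ embeds both
\begin{equation*}
\Hom\bigl(X\fus(Y\fus Z),T'\bigr)\qquad\text{and}\qquad
\Hom\bigl((X\fus Y)\fus Z,T'\bigr)
\end{equation*}
in the space of even forms on $X\otimes Y\otimes Z\otimes T$ invariant
under the $\g$-valued functions regular outside $z_1,z_2,0,\infty$.
Convergence and injectivity hold by Huang's theorem for $V^0$, and
invariance is the Jacobi identity.  By Lemma~\ref{lem:weyl}(a),
Eq.~\eqref{split}, and its four-point analogue, all three spaces have
the dimension of
$\Hom_\g(\overline X\otimes\overline Y\otimes\overline Z\otimes
\overline T,\oC)$.  Both embeddings are therefore bijective.  So the
associator of $\fus_0$ identifies the two spaces of $V$-homomorphisms
to~$T'$.  Maps to the modules $T_F'$ separate vectors, and hence the
associator descends to an even $V$-isomorphism
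$X\fus(Y\fus Z)\cong(X\fus Y)\fus Z$.

A general object of $\cK$ is the quotient of a module in $\cW$ by a sum
of images of modules in~$\cW$.  By naturality and the universal property
of $\fus$, the associator descends to all of~$\cK$.  The pentagon
identity is inherited from $\fus_0$, and the triangle identity is the
Jacobi identity for an intertwining operator.  The associator is still
characterized by taking products to iterates, so on $\cC$ it agrees with
the one used in Lemma~\ref{lem:rigid}.

\end{document}
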